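\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem*{quest}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{remark}[thrm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{int}}

\title{Hamiltonian collapsing and noncompact Lagrangian knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every properly embedded surface without compact components in a symplectic 4-manifold is smoothly isotopic to a Lagrangian surface and, if oriented, to a symplectic one. The isotopy can be arbitrarily small in the fine $C^0$ topology. In particular, every exotic plane in $\R^4$ has a Lagrangian representative. We also show that Lagrangian, symplectic, and smooth planes have the same isotopy classification. The Lagrangian statements are cases of a parametric, $C^0$-dense $h$-principle for proper Lagrangian embeddings of open manifolds, which we prove in all dimensions.
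\end{abstract}

\maketitle

\section{Introduction}

An \textit{exotic plane} is a smooth proper embedding of $\R^2$ in $\R^4$ that can be unknotted by a topological isotopy but by no smooth one. Gompf \cite{Gom25} constructed two uncountable families of exotic planes, and asked (Problem 6.14) whether an exotic plane can be Lagrangian, symplectic, or holomorphic. Some rigidity is known here: by Eliashberg and Polterovich \cite{EP96}, a Lagrangian plane that is linear outside a compact set is unknotted. Teng \cite{Ten25} nevertheless found an exotic plane with both Lagrangian and symplectic representatives, and introduced end Khovanov homology to detect it.

Teng's plane is an infinite stack of births and saddles between Legendrian links, so the radius has no local maxima on it. Such stacks cannot produce the planes in Gompf's second family, which require infinitely many maxima. This leaves the problem of deciding which planes are Lagrangian or symplectic.

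We show that all of them are. Neither the topology of the surface nor the ambient manifold matters.

\begin{thm}\label{thm-surface}
Let $(X,\omega)$ be a symplectic 4-manifold with a distance function $d$, and let $\Sigma\subset X$ be a properly embedded smooth surface with no boundary and no compact components. For every continuous function $\varepsilon:X\to(0,\infty)$, there is a smooth ambient isotopy $\phi_\tau$ such that $\phi_1(\Sigma)$ is Lagrangian and
\begin{equation}\label{eq-small}
d(x,\phi_\tau(x))<\varepsilon(x)\qquad\text{for all }x\in X,\ \tau\in[0,1].
\end{equation}
If $\Sigma$ is oriented, then $\phi_1(\Sigma)$ can instead be made symplectic, with the given orientation.
\end{thm}

Thus the standard symplectic $\R^4$ contains uncountably many smoothly distinct exotic Lagrangian planes. It also contains knotted Lagrangian planes that converge to a linear plane, in the $C^0$ sense, as fast as we please. These and other consequences are collected in Section \ref{sec-four}.

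For planes, the representatives are also unique.

\begin{thm}\label{thm-unique}
If two properly embedded Lagrangian planes in a symplectic 4-manifold are smoothly isotopic, then they are isotopic through Lagrangian planes. The same holds for symplectic planes that are smoothly isotopic as oriented surfaces.
\end{thm}

Together, the two theorems identify the Lagrangian, symplectic, and smooth isotopy classifications of oriented planes. The isotopy in Theorem \ref{thm-unique} is ambient and smooth; we do not claim that it is Hamiltonian.

In higher dimensions there are obstructions from algebraic topology, and they are the only ones.

\begin{thm}\label{thm-high}
Let $\Sigma^n\subset(X^{2n},\omega)$, $n\ge2$, be a properly embedded submanifold with no boundary and no compact components. Then $\Sigma$ is smoothly isotopic to a Lagrangian submanifold if and only if $\omega|_\Sigma$ is exact and the inclusion $T\Sigma\to TX|_\Sigma$ is homotopic, through fiberwise injective bundle maps, to one with Lagrangian image. In that case the isotopy can be chosen to satisfy \eqref{eq-small}, for any given $\varepsilon$.
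\end{thm}

We prove this for families as well (Theorem \ref{thm-family}). Compact components have to be excluded: by Laudenbach and Sikorav \cite{LS94}, a smooth embedding of a closed $n$-manifold in $\R^{2n}$ that is a $C^0$-limit of Lagrangian embeddings is already Lagrangian.

Gromov's methods for open manifolds \cite{Gro86,EM02} make $\Sigma$ Lagrangian near a spine and then compress $\Sigma$ into a neighborhood of that spine. The result is neither proper nor close to $\Sigma$. For a plane it is a small disk, and the knot type is lost. The closest flexibility results that we know of in the critical dimension are the Lagrangian caps of Eliashberg and Murphy \cite{EMu13}, which require $n\ge3$ and a loose negative end, and the theorem of Dimitroglou Rizell \cite{DR24} that a two-dimensional totally real concordance can be approximated by a Lagrangian one after its ends are sufficiently stabilized.

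Our proof also starts by making $\Sigma$ Lagrangian near the codimension-one skeleton of a fine triangulation. This leaves a defect in each top simplex. We move a defect into a neighboring simplex by reparametrizing $\Sigma$, and then make its image in $X$ follow it by a Hamiltonian isotopy. Repeating this sends all defects to infinity. The Hamiltonian isotopies come from a collapsing theorem, whose simplest case is the following.

\begin{thm}\label{thm-disk}
Let $D$ be a smoothly embedded closed disk of dimension at most $n$ in a symplectic $2n$-manifold. Then $D$ can be moved into any neighborhood of its center by a Hamiltonian isotopy compactly supported in any given neighborhood of $D$.
\end{thm}

No assumption is made on $\omega|_D$, which may have large area and varying rank. The statement fails for 3-disks in $\R^4$ (Remark \ref{rem-sharp}).

The collapse alternates between two moves, both of which have precedents. The first slides along the characteristics of a hypersurface, as in the symplectic excision of Karshon and Tang \cite{KT21}, where closed sets are likewise pushed to infinity. The second adapts the lifting step of symplectic folding \cite{LM95}. It is related to the twisting used for isosymplectic embeddings in \cite[Section 12.1]{EM02} and to the flexibility of symplectic disks in \cite{BO16}. In dimension four, the proofs of the four theorems use only elementary differential and symplectic topology. In higher dimensions we also use Gromov's $h$-principle for subcritical isotropic embeddings.

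Our Lagrangians may oscillate more and more rapidly toward infinity, whereas Teng's example meets an exhausting sequence of round spheres in Legendrian links. By Theorem \ref{thm-surface}, any obstruction to realizing a knot type must use some hypothesis of this kind.

\begin{quest}
Which planes in $\R^4$ have a Lagrangian representative with Legendrian slices on an exhausting sequence of spheres? Does end Khovanov homology give an obstruction?
\end{quest}

\subsection{Organization of the paper}
Section \ref{sec-back} sets up formal embeddings and states the parametric theorem. Section \ref{sec-collapse} proves the collapsing theorem and Theorem \ref{thm-disk}. Section \ref{sec-main} proves the parametric theorem and Theorem \ref{thm-high}. Section \ref{sec-four} deduces Theorems \ref{thm-surface} and \ref{thm-unique} and their consequences. The appendix contains the steps that are needed only when $n\ge3$.

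\section{Background on formal embeddings}\label{sec-back}

Manifolds are smooth and have no boundary unless stated otherwise. An isotopy is a smooth path of diffeomorphisms starting at the identity, with no condition on its support. Hamiltonian vector fields are defined by $\iota_{X_H}\omega=dH$.

Fix a symplectic manifold $(X^{2n},\omega)$ with $n\geq 2$, and a properly embedded submanifold $\Sigma^n$ without compact components. Let $B$ be a closed disk of parameters. The reader interested only in existence may take $B$ to be a point, with $\partial B=\varnothing$.

It is convenient to keep $\Sigma$ fixed and let the form vary. Thus we describe a family of submanifolds $f_p(\Sigma)$, where $f_p$ is a smooth family of diffeomorphisms of $X$, by the family of forms
\[
\omega_p=f_p^*\omega,\qquad p\in B.
\]
To \textit{apply} a family of isotopies $\phi_{p,\tau}$ is to replace $\omega_p$ by $\phi_{p,1}^*\omega_p$.

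For an open cover $\mathcal U$ of $X$, we call $\phi_{p,\tau}$ \textit{$\mathcal U$-small} if $x$ and $\phi_{p,\tau}(x)$ always lie in a common member of $\mathcal U$. For a fine enough cover this implies \eqref{eq-small}. By repeated star refinement, there is a cover $\mathcal V$ such that applying $n+1$ successive $\mathcal V$-small families amounts to applying one $\mathcal U$-small family.

We treat two cases at once. In the \textit{Lagrangian case}, an injective linear map $F:T_x\Sigma\to T_xX$ is \textit{admissible} for $\omega_p$ if $F^*\omega_p=0$. In the \textit{symplectic case}, we assume that $n=2$ and that $\Sigma$ is oriented, and $F$ is admissible if $F^*\omega_p>0$. We call $\Sigma$ admissible at $x$ if the inclusion of $T_x\Sigma$ is admissible.

\begin{defn}
A \textit{formal structure} is a smooth family of fiberwise injective bundle maps
\[
F_{p,s}:T\Sigma\to TX|_\Sigma,\qquad p\in B,\quad s\in[0,1],
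\]
covering the identity, such that $F_{p,0}$ is the inclusion and $F_{p,1}$ is admissible for $\omega_p$. It is \textit{trivial} at $(p,x)$ if it is independent of $s$ there. In that case $\Sigma$ is admissible for $\omega_p$ at $x$.
\end{defn}

Formal structures are the sections of a fiber bundle over $B\times\Sigma$. The fiber $\mathcal F$ consists of the paths of injective linear maps $\R^n\to\R^{2n}$ from a fixed map to an admissible one. By homotopy lifting, a formal structure can therefore be carried along any deformation of the forms $\omega_p$. We may prescribe how it is carried over a simplex, and it need only change near the places where something is deformed. We use this without further comment.

\begin{lemma}\label{lem-formal}
Suppose that $n=2$.
\begin{enumerate}
\item If $B$ is a point, then a formal structure exists.
\item If $B=[0,1]$ and $\Sigma$ is a plane that is admissible for all $p$ near $\partial B$, then there is a formal structure that is trivial for $p$ near $\partial B$.
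\end{enumerate}
\end{lemma}

\begin{proof}
The space of injective linear maps $\R^2\to\R^4$ is homotopy equivalent to $S^3\times S^2$, so it is simply connected. The admissible maps form a connected subspace. Indeed, the first column is any nonzero vector $e$, and the second ranges over $e^\omega\setminus\R e$ in the Lagrangian case and over an open half-space in the symplectic case. Hence $\mathcal F$ is path connected.

In (1), $\Sigma$ has the homotopy type of a graph. In (2), the pair $(B\times\Sigma,\partial B\times\Sigma)$ is homotopy equivalent to $(B,\partial B)$. In both situations, a connected fiber suffices to construct the section.
\end{proof}

The following is the general form of our result.

\begin{thrm}\label{thm-family}
Suppose that $\omega_p|_\Sigma$ is exact for all $p$, and that there is a formal structure which is trivial for $p$ near $\partial B$. Then for every open cover $\mathcal U$ of $X$, there is a $\mathcal U$-small family of isotopies $\phi_{p,\tau}$ such that $\Sigma$ is admissible for $\phi_{p,\tau}^*\omega_p$ whenever $\tau=1$ or $p\in\partial B$.
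\end{thrm}

\section{Hamiltonian collapsing}\label{sec-collapse}

In this section, $V$ is any $2n$-manifold with a smooth family of symplectic forms $\omega_p$, $p\in B$. A function on $B\times V$ has a Hamiltonian vector field on each fiber $\{p\}\times V$. For an open set $\Omega\subset B\times V$, let $\Ham(\Omega)$ be the group of time-one maps of the fiberwise flows generated by compactly supported functions on $[0,1]\times\Omega$.

\begin{defn}
For closed sets $A,A'\subset B\times V$, we write $A\searrow A'$ if for every open set $U\supset A'$ there is $h\in\Ham(B\times V)$ with $h(A)\subset U$.
\end{defn}

This relation is transitive. If $A\searrow A'\searrow A''$ and $U\supset A''$ is open, first choose $h'$ with $h'(A')\subset U$, and then choose $h$ with $h(A)\subset(h')^{-1}(U)$. Since the map that is applied last is chosen first, we never need to estimate the distortion caused by either map.

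Let $S\cong\Gamma\times\R$ be a properly embedded submanifold of $V$, with points written as $(y,t)$. For a smooth function $\rho$ on $B\times\Gamma$, put
\[
S_\rho=\{(p,y,t)\mid t\le\rho(p,y)\}\subset B\times V.
\]

\begin{thrm}[Collapsing]\label{thm-collapse}
If $\dim S\le n$ and $r:\Gamma\to[0,\infty)$ is smooth with compact support, then $S_r\searrow S_0$.
\end{thrm}

\subsection{Motion inside a symplectic submanifold}
We first show that any flow on a symplectic submanifold of codimension two can be imitated by an ambient Hamiltonian flow. The given flow need not preserve the symplectic form.

\begin{lemma}\label{lem-horizontal}
Let $M\subset B\times V$ be a smooth family of codimension-two symplectic submanifolds $M_p\subset(V,\omega_p)$, not necessarily proper. Let $w$ be a compactly supported vector field on $M$ tangent to the fibers $M_p$, and let $\Omega\subset B\times V$ be an open set containing $\supp w$. Then the time-one map of $w$ is a limit, uniformly on compact subsets of $M$, of maps $h|_M$ with $h\in\Ham(\Omega)$.
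\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of continuous maps $M\to M$ that are such limits. It is closed under locally uniform limits. It is also closed under composition. To approximate $f'\circ f$ on a compact set $K$, first choose $h'$ close to $f'$ on $f(K)$, and then choose $h$ so close to $f$ on $K$ that $h'\circ h$ is close to $h'\circ f$.

By the symplectic neighborhood theorem with parameters, each point of $\supp w$ has a neighborhood $M'\times D\subset\Omega$ meeting $M$ in $M'\times\{0\}$, on whose fibers
\[
\omega_p=\omega_p|_{M'_p}+d\zeta_1\wedge d\zeta_2.
\]
Here $M'$ is open in $M$, and $D$ is a disk with coordinates $\zeta=(\zeta_1,\zeta_2)$. For $a,b\in C_c^\infty(M')$, let $\varphi_b^s$ be the fiberwise Hamiltonian flow of $b$ on $M$, and set
\[
f_{a,b}(q)=\varphi_b^{a(q)}(q).
\]
We claim that $f_{a,b}\in\mathcal A$.

Given a small $\epsilon>0$, choose a function $\chi(\zeta)$ supported in $\{|\zeta|<\epsilon\}$ and equal to $1$ on $\{|\zeta|\le\epsilon/2\}$. Choose $\kappa>0$ with $\kappa\max|a|<\epsilon/2$. Define
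\[
H_1=\kappa\,a(q)\,\zeta_2\,\chi(\zeta),\qquad
H_2=b(q)\,G(\zeta),\qquad\text{where }G=\kappa^{-1}\zeta_1\chi(\zeta).
\]
Both Hamiltonians have compact support in $M'\times D$. Where $\zeta_2=0$ and $|\zeta_1|<\epsilon/2$, the vector field of $H_1$ is $\kappa a(q)\,\partial/\partial\zeta_1$. Its time-one map therefore takes $(q,0,0)$ to $(q,\kappa a(q),0)$, a point at which $G=a(q)$. The vector field of $H_2$ is $GX_b+bX_G$, and it preserves both $b$ and $G$. Its time-one map is
\[
(q,\zeta)\longmapsto\bigl(\varphi_b^{G(\zeta)}(q),\ \varphi_G^{b(q)}(\zeta)\bigr).
\]
The composition of the two maps takes $(q,0)$ to $(f_{a,b}(q),\zeta')$ for some $\zeta'$ with $|\zeta'|<\epsilon$. This proves the claim.

The Hamiltonian vector fields of local coordinate functions span the tangent spaces of $M_p$. Using a partition of unity, we can thus write $w=\sum_{l=1}^m a_lX_{b_l}$, with each pair $a_l,b_l$ as above. The maps
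\[
f_\tau=f_{\tau a_1,b_1}\circ\cdots\circ f_{\tau a_m,b_m}\in\mathcal A
\]
depend smoothly on $\tau$ and are the identity outside a fixed compact set. They satisfy $f_0=\id$ and $\partial_\tau f_\tau|_{\tau=0}=w$, so $f_\tau$ differs from the time-$\tau$ map of $w$ by $O(\tau^2)$. As in the convergence of Euler's method, Gronwall's inequality shows that $(f_{1/N})^N$ converges uniformly to the time-one map of $w$. Hence this map lies in $\mathcal A$.
\end{proof}

\subsection{Making a small dent}
Next we push the boundary of $S_\rho$ inward by a small amount. Keep the hypotheses of Theorem \ref{thm-collapse}.

\begin{lemma}\label{lem-dent}
Let $\lambda_0\in[0,1]$ and $(p_0,y_0)\in B\times\Gamma$. There are a neighborhood $O$ of $(p_0,y_0)$ and a number $\delta>0$ with the following property. If $\rho\le\rho'$ are both $\delta$-close to $\lambda_0r$ in the $C^1$ norm, and $\rho'-\rho$ has compact support in $O$, then $S_{\rho'}\searrow S_\rho$.
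\end{lemma}

\begin{proof}
\textit{Choosing a hypersurface.} Let $\Gamma_0\subset S$ be the graph of $\lambda_0r$, and let $x_0\in\Gamma_0$ be the point over $y_0$. The $\omega_{p_0}$-orthogonal complement of $T_{x_0}S$ has dimension at least $n$, while $\dim\Gamma_0\le n-1$. So this complement contains a vector $\xi_0\notin T_{x_0}\Gamma_0$. This is the only use of the bound on $\dim S$.

The nonzero covector $\iota_{\xi_0}\omega_{p_0}$ annihilates $T_{x_0}S$. It is therefore the differential at $x_0$ of a function $v$, defined near $x_0$, that vanishes on $S$. Near $x_0$, the set $Y=v^{-1}(0)$ is a hypersurface containing $S$. The fiberwise Hamiltonian vector field $\xi$ of $v$ is tangent to $B\times Y$ and spans the kernel of each $\omega_p|_Y$.

Choose a local projection $Y\to S$ whose differential at $x_0$ takes $\xi_0$ to a vector outside $T_{x_0}\Gamma_0$. If $\xi_0$ is tangent to $S$, then any projection works, and otherwise the image of $\xi_0$ can be prescribed freely. This gives local coordinates $(y,t,z)$ on $Y$ with $S=\{z=0\}$. After changing the sign of $v$ if necessary, we have $\xi(t-\lambda_0r)>0$ at $(p_0,x_0)$.

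Fix a small, relatively compact neighborhood $W\subset B\times Y$ of $(p_0,x_0)$ on which $\xi(t-\lambda_0r)\ge2c$ for some $c>0$. We take $W$ to be the product of an open set in the variables $(p,y,t)$ with a ball about $z=0$. Choose $O$ so that the graph of $\lambda_0r$ over $\overline O$ is a compact subset of $W$.

Given $\rho$ and $\rho'$, put $u=t-\rho(p,y)$, and let $\Lambda$ be the closure of $S_{\rho'}\setminus S_\rho$. If $\delta$ is small, then $\xi(u)\ge c$ on $W$, and $\Lambda$ is a compact subset of $W$ on which $0\le u\le2\delta$. We also take $\delta$ so small that the trajectories of $-\xi$ starting on $\Lambda$ stay in $W$ for time $2\delta/c$. These requirements on $\delta$ are independent of $\rho$ and $\rho'$. Each such trajectory then reaches
\[
M=W\cap\{u=0\}.
\]
Since $M_p$ is a hypersurface in $Y$ transverse to $\xi$, it is a symplectic submanifold of codimension two in $V$. Let $T\subset W$ be the union of the trajectory segments from $\Lambda$ to $M$, and let $A=T\cap M$. Both sets are compact. We will show that
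\[
S_{\rho'}\ \searrow\ S_\rho\cup A\ \searrow\ S_\rho.
\]

\textit{The first move.} Let $U\supset S_\rho\cup A$ be open. Choose $\eta>0$ with $T\cap\{u\le\eta\}\subset U$. The compact set $T\cap\{u\ge\eta\}$ misses $S_\rho\cup A$. So there is a function $a\ge0$ that is positive on this set and has compact support in the domain of $v$, away from $S_\rho\cup A$.

The Hamiltonian flow of $-av$ fixes $S_\rho\cup A$, and along $B\times Y$ it is the flow of $-a\xi$. It therefore maps $T$ into itself, and after a long time it maps $T$ into $T\cap\{u\le\eta\}$. Since $S_{\rho'}\subset S_\rho\cup T$, it carries $S_{\rho'}$ into $U$.

\textit{The second move.} Now let $U\supset S_\rho$ be open. In the coordinates $(p,y,z)$ on $M$, we have $M\cap S_\rho=\{z=0\}$. The set
\[
A^*=\{(p,y,sz)\mid(p,y,z)\in A,\ 0\le s\le1\}
\]
is compact in $M$, so $A^*\cap\{|z|\le\eta\}\subset U$ for some $\eta>0$. Choose $\theta\ge0$ with compact support in $M\setminus\{z=0\}$ and positive on $A^*\cap\{|z|\ge\eta\}$. After multiplying $\theta$ by a large constant, the time-one map of $w=-\theta\sum z_i\,\partial/\partial z_i$ takes $A$ into $U$.

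Apply Lemma \ref{lem-horizontal} with $\Omega=(B\times V)\setminus S_\rho$. We obtain a Hamiltonian map that fixes $S_\rho$ and takes $A$ into $U$.
\end{proof}

\subsection{Assembling the dents}

\begin{proof}[Proof of Theorem \ref{thm-collapse}]
Fix $\lambda_0\in[0,1]$. Cover $B\times\supp r$ by finitely many sets $O_1,\dots,O_m$ from Lemma \ref{lem-dent}. Choose functions $\theta_l\ge0$ with compact support in $O_l$ whose sum is $1$ on $B\times\supp r$. For $\lambda\le\lambda'$, the functions
\[
\rho_l=\lambda r+(\lambda'-\lambda)\,r\,(\theta_1+\cdots+\theta_l),\qquad 0\le l\le m,
\]
increase from $\lambda r$ to $\lambda'r$, and $\rho_l-\rho_{l-1}$ has compact support in $O_l$. If $\lambda$ and $\lambda'$ lie in a small enough neighborhood of $\lambda_0$, then the lemma applies to each consecutive pair. By transitivity, $S_{\lambda'r}\searrow S_{\lambda r}$.

Now subdivide $[0,1]$ into intervals, each contained in one such neighborhood. Transitivity gives $S_r\searrow S_0$.
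\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-disk}]
Let $k=\dim D\geq1$, let $U$ be a neighborhood of the center $x_0$, and let $\Omega$ be a neighborhood of $D$. Extend $D$ to a slightly larger open disk $D'\subset\Omega$. Choose an open set $V\subset\Omega\setminus\{x_0\}$ containing $S=D'\setminus\{x_0\}$ as a closed subset. Identify $S$ with the product of a $(k-1)$-sphere and $\R$, so that $\{t\le0\}\subset U$ and $\{t\le1\}=D\setminus\{x_0\}$. Apply Theorem \ref{thm-collapse} with $B$ a point and $r=1$, and extend the resulting isotopy by the identity.
\end{proof}

\begin{remark}\label{rem-sharp}
Removing a small open ball from the unit sphere in $\C^2$ leaves a 3-disk containing the Clifford torus. This torus has positive displacement energy \cite{Che98}, so Hamiltonian isotopies cannot move it into arbitrarily small balls.
\end{remark}

\section{The submanifold becomes Lagrangian}\label{sec-main}

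We now prove Theorem \ref{thm-family}, in both the Lagrangian and the symplectic case. Given $\mathcal U$, choose $\mathcal V$ as in Section \ref{sec-back}. Fix a smooth triangulation of $\Sigma$ so fine that the union of any two intersecting simplices lies in a member of $\mathcal V$. Write $\Sigma^{(j)}$ for the $j$-skeleton. We will apply $n$ families of $\mathcal V$-small isotopies to deal with $\Sigma^{(n-1)}$, and one more to deal with the top simplices.

\subsection{It is admissible near a skeleton}
This part of the argument is standard.

\begin{lemma}\label{lem-skeleton}
After applying $n$ families of $\mathcal V$-small isotopies, all stationary for $p$ near $\partial B$, we may assume that a neighborhood of $\Sigma^{(n-1)}$ in $\Sigma$ is admissible for every $\omega_p$.
\end{lemma}

\begin{proof}
For $j=0,\dots,n-1$ in turn, we make the formal structure trivial near $B\times\Sigma^{(j)}$. Suppose that this has been done for $j-1$. For the $j$-simplices $\sigma$, choose a locally finite family of disjoint open sets $T_\sigma\subset X$, each contained in a member of $\mathcal V$, with $T_\sigma\cap\Sigma^{(j)}=\Int\sigma$. Every change made for $\sigma$ will be compactly supported in $T_\sigma$ and stationary on a collar of $\partial B$ that depends only on $j$. The changes for all $j$-simplices then form one $\mathcal V$-small family.

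\textit{Step 1. We arrange that $F_{p,s}$ restricts to the inclusion on $T\sigma$, for all $s$.}

For $j=0$ there is nothing to do. Let $j=1$. The symplectic group acts transitively on nonzero vectors. By path lifting, there are symplectic automorphisms $R_{p,s}$ of $TX|_\sigma$ that agree with $F_{p,s}$ on $T\sigma$, and that equal the identity for $s=0$ and wherever $F$ is trivial. The formula $R_{p,\tau s}^{-1}F_{p,s}$, $\tau\in[0,1]$, deforms the formal structure over $\sigma$ to one of the required kind.

The case $j\ge2$ arises only for $n\ge3$. It is treated in the appendix, together with a preliminary adjustment of the edges.

\textit{Step 2. We make $F$ trivial at the points of $\sigma$.}

By path lifting, extend $F_{p,s}$ over $\sigma$ to automorphisms $A_{p,s}$ of $TX|_\sigma$ that equal the identity for $s=0$ and wherever $F$ is trivial. By Step 1, the endomorphism $(\partial_sA_{p,s})A_{p,s}^{-1}$ vanishes on $T\sigma$. It is therefore the linearization along $\sigma$ of a time-dependent vector field that vanishes on $\sigma$ and has compact support in $T_\sigma$.

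Apply the flow of this vector field. It fixes $\sigma$, and its derivative along $\sigma$ at time $\tau$ is $A_{p,\tau}$. Over $\sigma$, we carry the formal structure along by the formula
\[
s\longmapsto A_{p,\tau}^{-1}\,F_{p,\,\tau+s(1-\tau)}.
\]
At $\tau=1$ this is the trivial structure.

\textit{Step 3. We make $F$ trivial near $\sigma$.}

In the symplectic case admissibility is an open condition, so $\Sigma$ is already admissible near $\sigma$. In the Lagrangian case, the closed form $\omega_p|_\Sigma$ vanishes at the points of $\sigma$. The radial homotopy of a tubular neighborhood of $\sigma$ gives a primitive $\beta_p$ that vanishes to second order along $\sigma$. It vanishes identically near $\partial\sigma$, and also for $p$ near $\partial B$. If $\pi$ is a tubular projection onto $\Sigma$, then the forms
\[
\omega_p-\tau\,d(\pi^*\beta_p),\qquad\tau\in[0,1],
\]
are symplectic near $\sigma$, and the last one vanishes on $\Sigma$ there. By Moser's argument, near $\sigma$ they are the pullbacks of $\omega_p$ under an isotopy that fixes $\sigma$ to first order. Cut this isotopy off inside $T_\sigma$ and apply it.

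In both cases $\Sigma$ is now admissible near $\sigma$, so the trivial formal structure is defined there. It agrees with $F$ on $\sigma$, near $\partial\sigma$, and for $p$ near $\partial B$. Hence we can deform $F$ to agree with it on a neighborhood of $\sigma$.
\end{proof}

\subsection{The defects escape to infinity}
The formal structure is no longer needed. For each $n$-simplex, there is now a compact subset of its interior outside of which it is admissible for all $p$. We remove these defects in the following order.

\begin{lemma}\label{lem-order}
The $n$-simplices can be enumerated as $\sigma_1,\sigma_2,\dots$ so that each $\sigma_i$ shares an $(n-1)$-face with some $\sigma_{j(i)}$, where $j(i)>i$.
\end{lemma}

\begin{proof}
The dual graph is countable and locally finite. Its components are infinite, because $\Sigma$ has no compact components. Suppose that finitely many vertices have been enumerated and deleted, and that all components of the remaining graph are infinite. Let $e$ be the first remaining vertex in some fixed list of all vertices. Deleting $e$ creates finitely many finite components, each adjacent to $e$. Enumerate their vertices in order of decreasing distance from $e$ in the remaining graph, and then enumerate $e$.

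Each of these vertices has a neighbor that comes later. For $e$, this is a neighbor in an infinite component. The graph that is left again has only infinite components, so we can continue.
\end{proof}

Choose a locally finite family of open sets $N_i\subset X$ with $\sigma_i\subset N_i$, so small that each
\[
W_i=N_i\cup N_{j(i)}
\]
lies in a member of $\mathcal V$. Since a simplex has only $n+1$ neighbors, the family $\{W_i\}$ is also locally finite.

\begin{lemma}\label{lem-sweep}
There are smooth families of diffeomorphisms $\phi^i_p$ of $X$, for $i\ge0$, with $\phi^0_p=\id$ and with the following properties.
\begin{enumerate}
\item There are compact sets $C^i_m\subset\Int\sigma_m$, for $m>i$, such that $\Sigma$ is admissible for $(\phi^i_p)^*\omega_p$ outside $\bigcup_{m>i}C^i_m$.
\item $\phi^i_p(\sigma_m)\subset N_m$ for all $m>i$.
\item For $i\geq1$, there is an open set $V_i\subset W_i$ with $\phi^{i-1}_p(V_i)\subset W_i$, and a family of isotopies $k^i_{p,\tau}$ compactly supported in $V_i$, such that $\phi^i_p=\phi^{i-1}_p\circ k^i_{p,1}$.
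\item For $i\geq1$, $p\in\partial B$, and every $\tau$, all of $\Sigma$ is admissible for $(\phi^{i-1}_p\circ k^i_{p,\tau})^*\omega_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The case $i=0$ is Lemma \ref{lem-skeleton}. Suppose that $\phi^{i-1}_p$ has been constructed, and write $j=j(i)$ and $\omega'_p=(\phi^{i-1}_p)^*\omega_p$.

Let $S$ be the union of the interiors of $\sigma_i$, $\sigma_j$, and their common face. It is open in $\Sigma$ and meets no other $n$-simplex. It consists of two closed half-spaces glued along their boundaries, so there is a diffeomorphism $S\cong\R^{n-1}\times\R$ under which $S\cap\sigma_j=\{t\le0\}$. Define
\[
V_i=\{x\in W_i\mid\phi^{i-1}_p(x)\in W_i\text{ for all }p\in B\}\setminus(\Sigma\setminus S).
\]
This set is open because $B$ is compact. By (2) for $i-1$, we have $V_i\cap\Sigma=S$. In particular, $S$ is properly embedded in $V_i$.

Choose a compactly supported smooth function $r\ge0$ on $\R^{n-1}$ with
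\[
C^{i-1}_i\cup C^{i-1}_j\subset\{t<r(y)\}.
\]
Cut off the vector field $r(y)\,\partial/\partial t$ for large $|t|$, and extend it to a compactly supported vector field on $V_i$. Its flow $g_\tau$ preserves $S$, and $g_1$ takes $\{t\le0\}$ onto $\{t\le r(y)\}$.

Next, apply Theorem \ref{thm-collapse} to $S\subset V_i$ and the forms $\omega'_p$. By (2) for $i-1$, the open set
\[
U=\{(p,x)\in B\times V_i\mid\phi^{i-1}_p(x)\in N_j\}
\]
contains $S_0$. We obtain $\omega'_p$-Hamiltonian isotopies $h_{p,\tau}$, compactly supported in $V_i$, such that
\begin{equation}\label{eq-follow}
\phi^{i-1}_p\bigl(h_{p,1}(\{t\le r(y)\})\bigr)\subset N_j.
\end{equation}
Put $k^i_{p,\tau}=h_{p,\tau}\circ g_\tau$, and define $\phi^i_p$ by (3).

Since $h_{p,\tau}$ preserves $\omega'_p$, we have
\[
(\phi^{i-1}_p\circ k^i_{p,\tau})^*\omega_p=g_\tau^*\omega'_p.
\]
As $g_\tau$ is an isotopy preserving $\Sigma$, this gives (4). It also gives (1), with
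\[
C^i_j=g_1^{-1}(C^{i-1}_i\cup C^{i-1}_j)\subset\{t<0\}=\Int\sigma_j
\]
and with the other sets $C_m^i$, $m>i$, unchanged. Finally, $V_i$ meets $\bigcup_{m>i}\sigma_m$ only in $\{t\le0\}\subset\sigma_j$. By \eqref{eq-follow}, $\phi^i_p$ takes this set into $N_j$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-family}]
First apply Lemma \ref{lem-skeleton}. Then concatenate the paths $\phi^{i-1}_p\circ k^i_{p,\tau}$ from Lemma \ref{lem-sweep}, running the $i$th during $[1-2^{1-i},1-2^{-i}]$ and making it stationary near the endpoints. This gives a family of isotopies $\phi_{p,\tau}$ for $\tau\in[0,1)$.

During the $i$th interval, $\phi_{p,\tau}$ changes only on $V_i\subset W_i$, and its inverse changes only on $\phi^{i-1}_p(V_i)\subset W_i$. A compact subset of $X$ meets only finitely many $W_i$. On such a set, both $\phi_{p,\tau}$ and $\phi_{p,\tau}^{-1}$ are therefore independent of $\tau$ near $\tau=1$. It follows that the family extends smoothly to $\tau=1$, and that each $\phi_{p,1}$ is a diffeomorphism of $X$.

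If $\phi_{p,\tau}(x)\ne x$, let $i$ be the last step up to time $\tau$ for which $x\in V_i$. Then both $x$ and $\phi_{p,\tau}(x)$ lie in $W_i$. Thus the family is $\mathcal V$-small. Together with the $n$ families from Lemma \ref{lem-skeleton}, it forms a $\mathcal U$-small family.

Each point of $\Sigma$ lies outside $\bigcup_{m>i}\sigma_m$ for all large $i$. By property (1), $\Sigma$ is admissible everywhere at $\tau=1$. By property (4), it is admissible at all times when $p\in\partial B$.
\end{proof}

\begin{remark}
The reparametrizations $g_\tau$ alone would already remove all defects. However, their infinite composition would only be an embedding of $X$ onto an open subset of itself, and the image of $\Sigma$ would not be proper. The collapses maintain property (2), and this is what makes the inverses converge.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm-high}]
The two conditions hold for a Lagrangian submanifold and are preserved by isotopy, so they are necessary. They are sufficient by Theorem \ref{thm-family}, with $B$ a point.
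\end{proof}

\section{The four-dimensional setting}\label{sec-four}

A surface without compact components has $H^2(\Sigma;\R)=0$, so the exactness hypothesis in Theorem \ref{thm-family} is automatic when $n=2$.

\begin{proof}[Proof of Theorem \ref{thm-surface}]
Combine Lemma \ref{lem-formal}(1) with Theorem \ref{thm-family}, in the Lagrangian or the symplectic case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-unique}]
Let $\Sigma$ and $\Sigma'$ be the two planes. Let $f_p$, $p\in B=[0,1]$, be an isotopy from $\Sigma$ to $\Sigma'$ that is stationary near both ends. By Lemma \ref{lem-formal}(2), Theorem \ref{thm-family} applies to $\omega_p=f_p^*\omega$. The plane $f_p(\phi_{p,\tau}(\Sigma))$ is then Lagrangian (resp.\ symplectic) for $\omega$ whenever $p=0$, $\tau=1$, or $p=1$. Following these three sides of the $(p,\tau)$-square gives the required isotopy from $\Sigma$ to $\Sigma'$.
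\end{proof}

\subsection{Exotic and knotted planes}
Applying Theorem \ref{thm-surface} to the two families in \cite{Gom25} gives the following.

\begin{cor}
Every exotic plane is smoothly isotopic both to a Lagrangian plane and to a symplectic plane in $(\R^4,\omega_{\mathrm{std}})$. In particular, there are uncountably many smooth isotopy classes of exotic planes of either kind, including planes whose level diagrams all have infinitely many local maxima.
\end{cor}

In the same way, the exotic open annuli and M\"obius strips of Eli \cite{Eli26} have Lagrangian representatives. The next corollary shows that the theorem of \cite{EP96} does not extend to planes that are only $C^0$-asymptotic to a linear one. It also shows that Theorem \ref{thm-surface} has no holomorphic analogue.

\begin{cor}
For every smooth 2-knot $K\subset S^4$, there is a properly embedded Lagrangian plane in $(\R^4,\omega_{\mathrm{std}})$ whose complement is diffeomorphic to $S^4\setminus K$. Outside a compact set, it can be taken arbitrarily close to a linear Lagrangian plane in the fine $C^0$ topology. There is also a symplectic plane with this complement. If $K$ is the 2-twist-spun trefoil, then no homeomorphism of $\C^2$ takes either plane to a complex curve.
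\end{cor}

\begin{proof}
Make $K$ standard near one of its points, and delete that point from $S^4$. This gives a plane in $\R^4$ that agrees with a linear Lagrangian plane outside a compact set. Apply Theorem \ref{thm-surface} to it.

By \cite{Zee65}, the complement of the 2-twist-spun trefoil fibers over the circle, with fiber the punctured lens space $L(3,1)$ and with monodromy of order two. It is therefore finitely covered by $(S^3\setminus\{\text{3 points}\})\times S^1$, which has $H_3\cong\mathbb Z^2$. The complement of a complex curve in $\C^2$ is a Stein surface, as are its finite covers, and a Stein surface has $H_3=0$ by \cite{AF59}.
\end{proof}

\subsection{Compact surfaces}
Because the approximation is fine, all the symplectic rigidity of a compact surface can be confined to its boundary, or to a single point.

\begin{cor}
\leavevmode
\begin{enumerate}
\item Let $\Sigma$ be a closed connected smooth surface in a symplectic 4-manifold $X$, and let $x_0\in\Sigma$. There is an arbitrarily $C^0$-small topological isotopy, fixing $x_0$ and smooth elsewhere, after which $\Sigma$ is Lagrangian away from $x_0$.
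\item Let $\Sigma$ be a compact smooth surface without closed components, properly embedded in the standard closed 4-ball. There is an arbitrarily $C^0$-small topological isotopy, fixed on the boundary sphere and smooth in the interior, after which the interior of $\Sigma$ is Lagrangian.
\end{enumerate}
If $\Sigma$ is oriented, both statements also hold with ``symplectic'' in place of ``Lagrangian''.
\end{cor}

\begin{proof}
Let $Z$ be $\{x_0\}$ in (1) and the boundary sphere in (2). Apply Theorem \ref{thm-surface} in the complement of $Z$, with a small function $\varepsilon(x)\le\frac12d(x,Z)$. The isotopy and its inverse extend continuously by the identity on $Z$.
\end{proof}

\appendix
\section{Skeleta in higher dimensions}

Here we carry out Step 1 of Lemma \ref{lem-skeleton} for $2\le j\le n-1$. We are in the Lagrangian case, with $n\ge3$.

A \textit{formal isotropic embedding} of a simplex $\sigma$ in $(X,\omega)$ is an embedding $f$, together with a homotopy of fiberwise injective bundle maps over $f$ from $df$ to a map with isotropic image. We use Gromov's $h$-principle for subcritical isotropic embeddings, in its parametric, relative, and $C^0$-dense form.

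\begin{thrm}[{\cite{Gro86}, \cite[Section 12.4]{EM02}}]\label{thm-gromov}
Let $\sigma$ be a simplex of dimension $j<n$. Consider a family of formal isotropic embeddings of $\sigma$ in $(X^{2n},\omega)$, parametrized by $B$, whose homotopies are constant near a closed neighborhood $Z$ of $\partial(B\times\sigma)$. If $j=2$, assume that every embedding in the family has zero symplectic area. Then the family can be deformed, through formal isotropic embeddings and relative to $Z$, to one whose homotopies are constant everywhere. The underlying isotopy can be taken arbitrarily $C^0$-small.
\end{thrm}

To meet the area condition, we apply the following lemma at the start of the round $j=1$ in Lemma \ref{lem-skeleton}. The rest of that round fixes the edges pointwise, so it does not change the areas of the 2-simplices.

\begin{lemma}
After applying isotopies compactly supported in the sets $T_e$, where $e$ runs over the edges, we may assume that $\int_\Delta\omega_p=0$ for every 2-simplex $\Delta$ and every $p$. The isotopies are stationary for $p$ near $\partial B$.
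\end{lemma}

\begin{proof}
Let $C_*$ be the complex of finite real simplicial chains of $\Sigma$, and let $c_p:C_2\to\R$ be integration of $\omega_p$. Since $\omega_p|_\Sigma$ is exact, $c_p$ vanishes on cycles. Choose a linear map $\ell:C_1\to C_2$ with $\partial\ell\partial=\partial$, and put $b_p=c_p\circ\ell$. Then
\[
b_p(\partial\Delta)=c_p(\Delta)
\]
for every 2-simplex $\Delta$. Each $b_p(e)$ is smooth in $p$, and $b_p=0$ on a collar of $\partial B$. Choose a smooth function $\beta:B\to[0,1]$ that vanishes near $\partial B$ and equals $1$ outside this collar.

For each oriented edge $e$, choose a smooth family of $\omega_p$-Darboux charts in $T_e$, with coordinates $(x_1,y_1,\dots,x_n,y_n)$ in which $e$ is the oriented $x_1$-axis. Such a family exists because $B$ is a disk. Let $\chi(x_1)$ be a nonzero bump function with small support. Replace the axis by the graph
\[
x_2=\kappa\,\beta(p)\,\chi(x_1)\cos Nx_1,\qquad y_2=\mu(p)\,\chi(x_1)\sin Nx_1,
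\]
leaving the other coordinates unchanged. Along this graph,
\[
\int\sum_i x_i\,dy_i=\tfrac12\,\kappa\,\beta(p)\,\mu(p)\,N\int\chi^2.
\]
This equals $-b_p(e)$ if we take $\mu(p)=-2b_p(e)\big/\bigl(\kappa N\int\chi^2\bigr)$. Choosing $\kappa>0$ small and then $N$ large keeps the graph in the chart.

The linear isotopy from the axis to the graph extends to an ambient isotopy supported in the chart. Apply these isotopies for all edges. By Stokes' theorem, the area of $\Delta$ changes by $-b_p(\partial\Delta)=-c_p(\Delta)$.
\end{proof}

Now let $\sigma$ be a $j$-simplex with $2\le j\le n-1$, and write the current forms as $\omega_p=f_p^*\omega$. The embeddings $f_p|_\sigma$, with the homotopies $df_p\circ F_{p,s}|_{T\sigma}$, satisfy the hypotheses of Theorem \ref{thm-gromov}. The resulting isotopy is fixed near $\partial\sigma$ and is $C^0$-small, so we may assume that it takes place inside $f_p(T_\sigma)$. Pull it back by $f_p$, extend it to an ambient isotopy compactly supported in $T_\sigma$, and apply it.

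Restriction to $T\sigma$ is a fibration from injective maps on $T\Sigma|_\sigma$ to injective maps on $T\sigma$. It is also a fibration from the Lagrangian ones to the isotropic ones. Hence the deformation of formal isotropic embeddings lifts to a deformation of the formal structure over $\sigma$. At its end, $F_{p,s}$ restricts to the inclusion on $T\sigma$ for all $s$. This completes Step 1. \hfill$\square$

\end{document}
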